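# The largest eigenvalues of arbitrarily deformed Wigner and sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the joint fluctuations of the largest eigenvalues of $X+D$ and $Y^*\Sigma Y$, where $X$ is a Wigner matrix, $Y$ has independent entries, and $D,\Sigma$ are deterministic. We assume nothing about their rank, norm, eigenvectors or spectral shape, or about the aspect ratio of $Y$. For Gaussian entries we classify all limit laws. The same laws hold for general entries whenever an explicit scale $\sigma$ tends to zero. For $X+D$ this means that the fluctuations are smaller than one matrix entry, and the condition is sharp. We also give a sharp criterion for Tracy–Widom statistics, which covers spikes of growing rank.

## 1. Introduction

### 1.1 Previous results

Huang [Hu] located the outliers created by a perturbation of rank $M=o(N)$ to within $O(\sqrt{M/N})$ and left their joint law open. This is a case of a general question: how do the largest eigenvalues fluctuate when the deformation is arbitrary? To our knowledge, the best previous results cover three separate regimes.

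* **Regular edges.** Tracy–Widom fluctuations are known for general deformations under a regularity condition at the edge [EK, BPZ, LS1, LS2, KY2, AEKS]. The results for Dyson Brownian motion in [LY, HXX] likewise assume square-root behaviour.
* **Bounded rank.** The Baik–Ben Arous–Péché (BBP) transition is understood for Gaussian entries [BBP, Pe, BV, BGS], and there are non-Gaussian versions [FP, LZ]. Separated outliers can have non-universal fluctuations [CDF, KY1].
* **Growing rank.** Péché [Pe] proved the Tracy–Widom law for a spike of diverging multiplicity, using exact formulas for the GUE. For general entries there are first-order results [Hu, ABK], and Gaussian limits for separated divergent population spikes [CHP].

We treat these regimes, and those between them, in one theorem.

### 1.2 Results

Let $\beta=1$ (real matrices) or $\beta=2$ (complex matrices). Let $X$ be $N\times N$ self-adjoint and let $Y$ be $p\times n$. Their entries are *admissible* if:

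* they are centred and independent, up to the symmetry of $X$;
* their 100th absolute moments are bounded by a fixed constant;
* $\mathbb E|X_{ij}|^2=1$ for $i\ne j$ and $\mathbb E|Y_{ij}|^2=1$, and for $\beta=2$ the squares of these entries have mean zero.

"Gaussian" means GOE or GUE for $X$, and standard Gaussian entries for $Y$.

**Wigner model.** Let $D$ be any self-adjoint matrix. Choose $\xi>\lambda_1(D)$ so that $R_1=(\xi-D)^{-1}$ satisfies $\operatorname{Tr}R_1^2=1$. Put
$$E=\xi+\operatorname{Tr}R_1,\qquad \sigma^3=\operatorname{Tr}R_1^3,\qquad x_i=\frac{\lambda_i(X+D)-E}{\sigma}.$$

**Covariance model.** Let $\Sigma\ge0$ be any nonzero $p\times p$ matrix. Let $n\to\infty$, with $p$ arbitrary. Choose $\xi>\lambda_1(\Sigma)$ so that $R_1=n^{-1/2}\Sigma(\xi-\Sigma)^{-1}$ satisfies $\operatorname{Tr}R_1^2=1$. Put
$$E=\sqrt n+\operatorname{Tr}R_1,\qquad \sigma^3=\operatorname{Tr}R_1^3+n^{-1/2},\qquad x_i=\frac1\sigma\Big(\frac{\lambda_i(Y^*\Sigma Y)}{\xi\sqrt n}-E\Big).$$

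Eigenvalues are in decreasing order, and $x_i=-\infty$ beyond the dimension. Let $r_1\ge r_2\ge\cdots$ be the eigenvalues of $R_1$, padded with zeros. The sequence $(r_i/\sigma)$ lies in
$$\nabla=\Big\{b_1\ge b_2\ge\dots\ge0:\ \sum b_i^3\le1\Big\},$$
which is compact under coordinatewise convergence.

**Theorem 1.** For each $\beta$ there is a weakly continuous family $(Q_b)_{b\in\nabla}$ of laws on decreasing sequences in $[-\infty,\infty)$ with the following properties. Consider any sequence of either model such that $r_i/\sigma\to b_i$ for every $i$.

(a) If the entries are Gaussian, then $(x_i)\Rightarrow Q_b$ in finite-dimensional distributions.

(b) If $\sigma\to0$, then $(x_i)\Rightarrow Q_b$ for all admissible entries.

(c) $Q_0$ is the Airy$_\beta$ point process, and $Q_b\ne Q_0$ for $b\neq0$. Under every $Q_b$, the point $x_1$ is finite and non-constant.

(d) In the Wigner model, if $D$ is diagonal and $\inf\sigma>0$, then the convergence of $x_1$ to its $Q_b$-law fails for some admissible entries with the same variances as the Gaussian ensemble.

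By compactness, every sequence of models has a subsequence of this kind. Every $b\in\nabla$ occurs. Section 2 describes $Q_b$ through explicit formulas for its cumulants.

**Theorem 2.** If $r_1/\sigma\to0$, then for all admissible entries $(x_i)$ converges to the Airy$_\beta$ process. In particular $x_1$ converges to the Tracy–Widom law. Conversely, if the entries are Gaussian or $\sigma\to0$, convergence to the Airy$_\beta$ process implies $r_1/\sigma\to0$.

In the Wigner model the criterion reads
$$\sum_i\Big(\frac{\xi-\lambda_1(D)}{\xi-\lambda_i(D)}\Big)^3\longrightarrow\infty .$$
The usual regularity assumption is $r_1=O(N^{-1/2})$, whereas $r_1=o(N^{-1/6})$ already implies our criterion.

**Corollary 3.** Write $D=\sqrt N\,P_N$, so that the usual normalization is $X/\sqrt N+P_N$. The following hold for all admissible entries and all eigenvectors of $P_N$ or $\Sigma$.

(a) If the multiplicity of the largest eigenvalue of $P_N$ or $\Sigma$ tends to infinity, however slowly, the limit is Airy$_\beta$. No other condition on the spectrum is needed.

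(b) Let the nonzero eigenvalues of $P_N$ be $\theta-a(i-1)/M$ for $1\le i\le M=o(N)$, with $\theta>1$ and $0<a<\theta$ fixed. If $M\gg\sqrt N$, the largest eigenvalues of $X/\sqrt N+P_N$ have Airy$_\beta$ fluctuations on the scale $(MN)^{-1/3}$. If $M=O(\sqrt N)$, then $\sigma\asymp r_1\asymp1$, so the threshold is sharp by Theorem 1(a), (c), (d).

(c) The critical BBP limit theorems of Bloemendal and Virág [BV], for real and complex Gaussian Wigner and Wishart matrices, remain valid.

Our results concern any fixed number of top eigenvalues. We do not compute the entry-dependent laws that arise for non-Gaussian entries when $\sigma\not\to0$.

### 1.3 Method

All estimates are in terms of $\sigma$, and the dimension may be arbitrarily large compared with $1/\sigma$. This rules out union bounds over coordinates.

Section 2 proves (a) and (c) by an exact resummation of ribbon graphs. It uses the moment method of [So] and the graph reduction of [Ok, FS]. Section 3 proves a Gaussian resolvent bound at one spectral parameter, by the method of characteristics [AH, vSW]. Section 4 is a Green function comparison in the spirit of [EYY, KY2]. Its main new point is that we include the resolvent bound in the test function, as a cutoff whose derivatives are controlled by that same bound. No prior local law for non-Gaussian entries is needed.

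Replacing $\Sigma$ by $\Sigma+\varepsilon_nI$ with $\varepsilon_n$ small enough, we assume $\Sigma>0$. We write
$$\Lambda=R_1^{-1}+\sqrt n=\xi\sqrt n\,\Sigma^{-1}.$$
Implicit constants never depend on the dimensions, $D$ or $\Sigma$. Auxiliary notation is local to each section.

## 2. The Gaussian limit laws

We start with the Gaussian covariance model, where we may take $\Sigma$ diagonal. Put
$$S=Y^*\Lambda^{-1}Y,\qquad h=\sigma/E\to0,\qquad b_*=(\sigma\sqrt n)^{-1}\le n^{-1/3}.$$
For the positive eigenvalues of $S$ let $y_i=h^{-1}\log(\lambda_i(S)/E)$. Since $x_i=(e^{hy_i}-1)/h$, it suffices to study the $y_i$. The function $Z(t)=\sum_ie^{ty_i}$ satisfies $Z(hk)=\operatorname{Tr}(S/E)^k$ for integers $k\ge1$.

Since $r_i/\sigma\le i^{-1/3}$, we have weak convergence of probability measures on $[0,1]$:
$$\sum_i(r_i/\sigma)^3\delta_{r_i/\sigma}+nb_*^3\delta_0\ \longrightarrow\ \mu:=\sum_ib_i^3\delta_{b_i}+\Big(1-\sum_ib_i^3\Big)\delta_0. \tag{2.1}$$
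For positive arguments and $d\ge3$ define
$$\kappa(w)=\int\frac{w^2\,\mu(dx)}{1+wx},\qquad V(w_1,\dots,w_d)=\int\frac{x^{d-3}\,\mu(dx)}{\prod_j(1+w_jx)}.$$
Let $w(s)$ be the inverse function of $\kappa$, and let $\kappa[w_1,w_2]$ be the divided difference of $\kappa$. Differentiation gives
$$\kappa\le w\kappa'\le2\kappa,\qquad 0<w\kappa''\le\kappa'. \tag{2.2}$$

### 2.1 The graph expansion

By Wick's formula, the joint cumulant of $\operatorname{Tr}S^{k_1},\dots,\operatorname{Tr}S^{k_m}$ is a sum over connected gluings of polygons with $2k_1,\dots,2k_m$ sides. Each gluing is a bipartite ribbon graph with $m$ labelled faces, oriented if $\beta=2$. A black vertex of degree $d$ has weight $\operatorname{Tr}\Lambda^{-d}$, and a white vertex has weight $n$.

The *excess* of a graph is $g=\#\text{edges}-\#\text{vertices}$. Euler's formula gives $m\le g+2$. Let $C_{m,g}(k)\ge0$ be the contribution of excess $g$, and put
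$$\nu^{(n)}_{m,g}=\sum_kC_{m,g}(k)\prod_a(k_aE^{k_a})^{-1}\,\delta_{hk}.$$
Write $z_a=Ee^{hs_a}$. Counting the rootings of each face shows that the Laplace transform of this measure at $s\in(0,\infty)^m$ is
$$F_{m,g}=(2/\beta)^m\sum_\Gamma\frac{\operatorname{weight}(\Gamma)}{|\operatorname{Aut}\Gamma|}.$$
Here $\Gamma$ runs over unrooted graphs, and each white corner in face $a$ carries an extra factor $1/z_a$.

For $g\ge1$, repeatedly delete the leaves of $\Gamma$ and then erase its vertices of degree two. What remains is its *kernel*: a ribbon graph with the same faces and excess, all degrees at least three, and at most $3g$ edges. Its vertices are coloured, not necessarily properly. We recover $\Gamma$ by subdividing edges and attaching trees at corners. By the orbit–stabilizer formula, we may sum over kernels with weight $1/|\operatorname{Aut}|$ and then freely over these decorations.

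**Trees.** Summing over the trees attached at a black or a white corner replaces its factor by
$$M_1=(\Lambda-\operatorname{Tr}M_2)^{-1}\qquad\text{or}\qquad M_2=(z-\operatorname{Tr}M_1)^{-1}I_n,$$
respectively. The series have nonnegative terms, so they converge to the minimal positive solution of this system. Write $\operatorname{Tr}M_2=\sqrt n-u$ and $u=w/\sigma$. Then $M_1=R_1(1+uR_1)^{-1}$ and $M_2=n^{-1/2}(1-wb_*)I_n$. Using $\operatorname{Tr}R_1^2=1$, the system becomes
$$\frac{z-E}\sigma=\kappa_n(w):=w^2\Big(\sum_i\frac{(r_i/\sigma)^3}{1+wr_i/\sigma}+\frac{nb_*^3}{1-wb_*}\Big). \tag{2.3}$$
For $z>E$ the minimal solution is given by the root $w\in(0,1/b_*)$. By (2.1), $\kappa_n\to\kappa$ locally uniformly with all derivatives. Hence the root $w_a$ belonging to $z_a$ tends to $w(s_a)$.

**Paths.** Consider an edge between faces $a$ and $a'$, possibly equal. Black and white vertices of degree two on it have weights $\alpha_1$ and $\alpha_2$, where $\alpha_j=\operatorname{Tr}M_j(z_a)M_j(z_{a'})$. Summing over subdivisions gives
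$$\frac{1}{1-\alpha_1\alpha_2},\qquad\frac{\alpha_2}{1-\alpha_1\alpha_2},\qquad\frac{\alpha_1}{1-\alpha_1\alpha_2}$$
for black–white, black–black and white–white edges. Taking the divided difference of $z=n/(\sqrt n-u)+\operatorname{Tr}M_1$ in $u$ gives
$$1-\alpha_1\alpha_2=\alpha_2\sigma^2\kappa_n[w_a,w_{a'}]. \tag{2.4}$$

### 2.2 The limit at fixed excess

A black or white kernel vertex of degree $d$ has weight
$$\sigma^d\sum_i\prod_{\text{corners}}\frac{r_i/\sigma}{1+w_ar_i/\sigma}\qquad\text{or}\qquad\sigma^d\,nb_*^d\prod_{\text{corners}}(1-w_ab_*).$$
These powers of $\sigma$ cancel exactly against those in (2.4). We have $\alpha_2\to1$ and $\alpha_1=1-O(\sigma^2)$. A numerator $\alpha_1$ occurs only next to a white vertex, and $\sigma^2nb_*^3=b_*\to0$. So all edge numerators may be replaced by $1$. Summing over colourings and using (2.1), we obtain for $g\ge1$
$$F_{m,g}\longrightarrow(2/\beta)^m\sum_{\mathcal K}\frac1{|\operatorname{Aut}\mathcal K|}\prod_{\text{vertices}}V\big((w(s_a))_{\text{corners}}\big)\prod_{\text{edges}}\frac1{\kappa[w(s_a),w(s_{a'})]}. \tag{2.5}$$
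The sum is over the finitely many uncoloured kernels of excess $g$ with $m$ labelled faces.

For $g=0$, deleting leaves produces a cycle. It is an annulus if $m=2$ and a Möbius band if $m=1$. Summing over its length gives
$$F_{m,0}=-c_m\log(1-\alpha_1\alpha_2),\qquad c_2=2/\beta,\quad c_1=1/\beta-1/2.$$
By (2.4), $\partial_{s_1}F_{m,0}$ converges to the corresponding derivative of $-c_m\log\kappa[\cdot,\cdot]$.

For $g=-1$ the graphs are trees, and
$$-\partial_sF_{1,-1}=h(z\operatorname{Tr}M_2-n)=e^{hs}(\sigma\sqrt n-w)-hn.$$
Since $h\sigma\sqrt n\le\sigma^2\le2$, we get $\partial_s^3F_{1,-1}\to w''(s)$.

By the continuity theorem for Laplace transforms, each $\nu^{(n)}_{m,g}$ converges vaguely on $(0,\infty)^m$ to a measure $\nu_{m,g}$ that depends only on $b$ and $\beta$. The last two computations and (2.2) give
$$\int t^2e^{-st}d\nu_{1,-1}=w'(s)-w'(\infty),\qquad\int t_1e^{-s\sum t_a}d\nu_{m,0}\lesssim\frac{\kappa''}{\kappa'^2}(w(s))\le\frac1s. \tag{2.6}$$

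### 2.3 Summation over the excess

A kernel with $e$ edges and $v$ vertices is encoded by a permutation of $2e$ labelled half-edges with $v$ cycles, a matching, a twist on each edge, and face labels. There are at most $(2e)!\,4^e/v!$ such permutations. So these kernels have total weight
$$\sum\frac1{|\operatorname{Aut}\mathcal K|}\le m!\,8^e\frac{(2e-1)!!}{v!}\le m!\,16^ee^g.$$
Summing over $e\le3g$ gives at most $m!\,(Cg)^g$.

Take all $z_a$ equal to $z>E$. Put $\theta=1-u/\sqrt n\in(0,1)$ and $A=n^{-1/2}+\operatorname{Tr}R_1^2M_1$. Then
$$\alpha_1\le\operatorname{Tr}R_1M_1=1-u\operatorname{Tr}R_1^2M_1,\qquad\alpha_2=\theta^2\le1-un^{-1/2},$$
so $1-\alpha_1\alpha_2\ge uA/2$. A black vertex of degree $d$ weighs at most $u^{3-d}\operatorname{Tr}R_1^2M_1$, and a white one at most $\theta^du^{3-d}n^{-1/2}$. Every edge receives a factor $\theta$, either from a white endpoint or from its numerator $\alpha_2$. By (2.3), $z-E\le u^2A/\theta$. Hence a kernel, summed over colourings, weighs at most
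$$(2\theta)^e(u^3A)^{-g}\le8^g\big(u(z-E)\big)^{-g}=8^g\big(w\kappa_n(w)\big)^{-g}.$$
In particular the limit (2.5) for $m=1$ vanishes as $s\to\infty$. So no mass escapes to $t=0$, and this limit is the Laplace transform of $\nu_{1,g}$.

Now choose $z$ so that $\kappa_n(w)=g$. By (2.3), $w\ge\min(\sqrt{g/2},1/(2b_*))$. Also $(z/E)^k\le e^{ghk}$. Therefore
$$\nu^{(n)}_{m,g}((0,T]^m)\le m!\,\big(Ce^{mT}\max(g^{-1/2},b_*)\big)^g.$$
Since $b_*\to0$, dominated convergence shows that $\sum_g\nu^{(n)}_{m,g}\to\sum_g\nu_{m,g}$ vaguely. We also obtain
$$\sum_{g\ge1}\nu_{m,g}((0,T]^m)\le C\,m!\qquad\text{if }mT\le2. \tag{2.7}$$

### 2.4 Proof of Theorem 1(a)

The functions $L_m(t)=\mathbb E\prod_{a\le m}Z(t_a)$ are nonnegative and convex. By the moment–cumulant formula, the Riemann sums of $L_m(t)\prod dt_a/t_a$ on the lattice $(h\mathbb N)^m$ converge vaguely. A convex function is bounded at a lattice point by its average over a lattice cube centred there. So the $L_m$ are locally bounded, hence locally equicontinuous, and they converge locally uniformly on $(0,\infty)^m$.

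Now $L_m$ is the Laplace transform of the $m$-th moment measure of $\sum\delta_{y_i}$. By the continuity theorem, these measures converge weakly after multiplication by $e^{y_1+\dots+y_m}$. Thus all joint moments of the sums $\sum_if(y_i)$ converge, for $f\ge0$ bounded, continuous and zero on a left half-line.

We check that the limiting moments determine a law. Fix $j$ and let $T=1/j$. By (2.6) and (2.7), the limiting cumulant of order $m\le j$ of $\int_T^{2T}Z(t)\,dt/t$ is at most $Cj^2m!$. Its limiting $j$-th moment is therefore at most
$$\sum_{\text{partitions of }\{1,\dots,j\}}\ \prod_{\text{blocks }B}Cj^2|B|!\ \le\ (Cj^2+2j)^j.$$
The inequality follows by inserting the elements one at a time into ordered blocks. So the limiting $j$-th moment of $\sum f(y_i)$ is at most $(C_fj^2)^j$.

The variables $\pm(\sum f(y_i))^{1/2}$, with independent random signs, thus have limiting moments at most $(C_fj)^j$, and the method of moments applies to them jointly. The point processes therefore converge in law on $(-\infty,\infty]$. There is no point at $+\infty$, because $\mathbb EZ(1)$ is bounded. Hence the ordered points converge to a law $Q_b$ that depends only on $b$ and $\beta$. Under $Q_b$, the $m$-th cumulant measure of $Z(t)\,dt/t$ is $\sum_g\nu_{m,g}$.

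Finite sequences with $\sum b_i^3=1$ are dense in $\nabla$. Each is obtained by fixing $R_1=\operatorname{diag}(b)/\|b\|_2$ and letting $n\to\infty$. A diagonal argument now defines $Q_b$ for all $b\in\nabla$ and proves continuity in $b$.

For fixed $R_1$, the matrix $(YY^*-n)/\sqrt n$ converges to a GOE or GUE matrix $X$. Hence
$$\Lambda^{-1/2}YY^*\Lambda^{-1/2}-E\ \Rightarrow\ X-R_1^{-1}-\operatorname{Tr}R_1 .$$
The right side is the centred Wigner model with the same $R_1$. So the Gaussian Wigner model has *exactly* the law $Q_{(r_i/\sigma)}$, and continuity completes the proof of (a). ∎

### 2.5 Proof of Theorem 1(c)

For $D=0$ we have $E=2\sqrt N$, $\sigma=N^{-1/6}$ and $r_1/\sigma\to0$. So $Q_0$ is the Airy$_\beta$ process, whose top point is unbounded above [RRV].

Under $Q_b$ put $\mathcal N_s=s^2\int_0^1te^{-st}Z(t)\,dt$. By (2.6), (2.7) and dominated convergence, as $s\to\infty$,
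$$\mathbb E\mathcal N_s=s^2(w'(s)-w'(\infty))+O(1),\qquad\operatorname{Var}\mathcal N_s\lesssim\frac{w\kappa''}{\kappa'}\Big|_{w=w(s/2)}+o(1)=O(1). \tag{2.8}$$

**Finiteness.** If $\kappa'(\infty)=\infty$, the main term of the mean is $\kappa^2/\kappa'\ge w\kappa/2\to\infty$. Otherwise $\sum b_i^3=1$ and $\kappa'(\infty)-\kappa'(w)=\sum b_i^2(1+wb_i)^{-2}$. The main term is then asymptotic to $\sum(wb_i/(1+wb_i))^2$, which diverges unless $b$ has finite support.

Whenever the mean diverges, (2.8) gives $\mathcal N_s\to\infty$ in probability, so there are infinitely many finite points. In the remaining case $Q_b$ is the law of a finite Gaussian Wigner model.

**The law $Q_b$ differs from $Q_0$.** For $b=0$ we have $\kappa(w)=w^2$. Then $\nu_{2,0}$ is nonzero and dilation invariant, so $\operatorname{Var}\mathcal N_s$ has a positive limit. Suppose $Q_b=Q_0$. If $\kappa'(\infty)$ were finite, concavity of $\kappa'$ would give $w\kappa''\to0$, contradicting (2.8). So $w'(\infty)=0$. Comparing means gives $w(s)\sim\sqrt s$. But $\kappa(w)/w^2\to1-\sum b_i^3$, so $b=0$.

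**Non-constancy.** For $m=1$, the trivalent kernels contribute $a_g\big(V(w,w,w)^2/\kappa'(w)^3\big)^g$ to (2.5), where $a_g\ge0$ does not depend on $b$. For $b=0$ no other kernels contribute. If the sum over $g$ were finite at some $s$, then $\int_1^\infty e^{-st}\,\mathbb EZ(t)\,dt/t$ would be finite, and the top Airy point would be at most $s$. So $\sum a_gx^g=\infty$ for all $x>0$.

By (2.7), it follows that $\int_1^\infty e^{-st}\,\mathbb EZ(t)\,dt/t=\infty$ for every $b$ and $s$. But $x_1\le a$ would imply $\mathbb EZ(t)\le e^{(t-1)a}\,\mathbb EZ(1)$ for $t\ge1$. So $x_1$ is unbounded above. ∎

## 3. A Gaussian resolvent bound

In Sections 3 and 4 we assume $\sigma\to0$ and treat both models together.

In the Wigner model put $R=R_1$. There is one block, with projection $\Pi_1=I$, and we set $1'=1$. In the covariance model put
$$X=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad R=R_1\oplus n^{-1/2}I_n.$$
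There are two blocks, with projections $\Pi_1,\Pi_2$, and we set $1'=2$, $2'=1$. In both cases
$$\operatorname{Tr}\Pi_aR^2=1,\qquad\operatorname{Tr}R^3=\sigma^3,\qquad0<R\le\sigma.$$
Define
$$\mathcal S[A]=\sum_a\operatorname{Tr}(\Pi_{a'}A)\,\Pi_a,\qquad H=X-R^{-1}-\mathcal S[R].$$
Thus $H=X+D-E$ in the Wigner model, and $H=X-(\Lambda\oplus EI_n)$ in the covariance model. Finally put
$$q=100,\qquad K=|\log\sigma|^3,\qquad T(G)=\sigma R^{-1}(G-R)R^{-1}.$$

**Proposition 4.** Let the entries be Gaussian. There are a deterministic matrix $\Xi$, with $\operatorname{Im}\Xi>0$ and $\|\Xi\|\lesssim K^2\sigma$, and an event $\Omega$ with $\mathbb P(\Omega)\to1$, such that $G=(\Xi-H)^{-1}$ satisfies
$$\mathbb E\,\mathbf 1_\Omega|\langle x,T(G)y\rangle|^q\lesssim K^q$$
for all deterministic unit vectors $x,y$.

**Proof.** *Choice of $\Xi$.* Let $\omega=\sum\omega_a\Pi_a$, where $\omega_a=1/\sigma+\mathrm iy_a$ and $y_a\asymp K/\sigma$. Put $M=R(1+\omega R)^{-1}$, and
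$$\varepsilon_a=1-\operatorname{Tr}\Pi_a|M|^2,\qquad v_a=-\operatorname{Im}\operatorname{Tr}\Pi_aM=y_a(1-\varepsilon_a).$$
For $0<r\le\sigma$ we have $r/(2\sigma)\le1-|1+\omega_ar|^{-2}\le2|\omega_a|r$. Hence $\varepsilon_a>0$ and $\sigma^2/2\le\sum_a\varepsilon_a\lesssim K\sigma^2$.

With one block take $y_1=K/\sigma$. With two blocks take $y_{1,2}=(1\pm\delta)K/\sigma$. Then
$$(y_1-v_2)-(y_2-v_1)=(K/\sigma)\big(4\delta+O(K\sigma^2)\big),$$
which vanishes for some $\delta=O(K\sigma^2)$. In both cases $\eta:=y_a-v_{a'}$ is now independent of $a$. It is the average of the numbers $y_a\varepsilon_a$, so $\eta\gtrsim K\sigma$. Put $v=\min v_a\asymp K/\sigma$, $\bar v=\max v_a$ and $\eta_t=\eta+(1-t)v$. Then
$$v\eta\gtrsim K^2,\qquad\bar v/v=1+O(K\sigma^2),\qquad\eta_0/\eta_1\lesssim\sigma^{-2},\qquad\int_0^1\eta_t^{-2}dt\lesssim K^{-2}. \tag{3.1}$$
Set $\Xi=\omega+\mathcal S[M-R]$. Then $\operatorname{Im}\Xi=\eta$. Since $\operatorname{Tr}\Pi_a(M-R)=-\omega_a+O(|\omega_a|^2\sigma^3)$, we have $\|\Xi\|\lesssim K^2\sigma$.

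*The flow.* Let $X_t$ be the matrix Brownian motion with $X_0=0$ and $X_1=X$. Put
$$G_t=(M^{-1}+t\mathcal S[M]-X_t)^{-1}.$$
Then $G_0=M$, $G_1=G$ and $\operatorname{Im}G_t^{-1}\ge\eta_t$. Writing $J_x=-\operatorname{Im}\langle x,G_tx\rangle$, we get
$$\|G_t\|\le1/\eta_t,\qquad\|G_tx\|^2,\ \|G_t^*x\|^2\le J_x/\eta_t. \tag{3.2}$$
Itô's formula gives
$$dG_t=G_t\,dX_t\,G_t+G_t\big(\mathcal S[G_t-M]+B_t\big)G_t\,dt. \tag{3.3}$$
Here $B_t=0$ if $\beta=2$. If $\beta=1$, it is $G_t^{\mathsf T}$ in the Wigner model, and the off-diagonal blocks of $G_t^{\mathsf T}$ in the covariance model. In all cases $\|B_t\|\le1/\eta_t$.

*Traces.* Let $\Delta_t=\max_a|\operatorname{Tr}\Pi_a(G_t-M)|$. Let $\tau$ be the first time at which $\Delta_t=K/\eta_t$, or $\tau=1$ if there is none. For $t\le\tau$, (3.2) bounds the squared Hilbert–Schmidt norms of $G_t\Pi_a$ and $G_t^*\Pi_a$ by
$$a_t:=(\bar v+K/\eta_t)/\eta_t\lesssim v/\eta_t.$$
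So the martingale part of $\operatorname{Tr}\Pi_aG_t$ has quadratic variation $\lesssim\int_0^tv\eta_s^{-3}ds\lesssim\eta_t^{-2}$. Apply Doob's inequality on each of the $O(|\log\sigma|)$ dyadic ranges of $\eta_t$. With probability $1-O(|\log\sigma|/K)$, these martingales are at most $K^{1/2}/\eta_t$ for all $t\le\tau$. On that event, (3.3) yields
$$\Delta_t\le\frac{CK^{1/2}}{\eta_t}+\int_0^ta_s\Delta_s\,ds.$$
By (3.1), $\exp\int_s^ta_r\,dr\lesssim\eta_s/\eta_t$. Gronwall's lemma gives $\Delta_t\lesssim K^{1/2}|\log\sigma|/\eta_t=o(K/\eta_t)$. Hence $\Omega=\{\tau=1\}$ has probability tending to one.

*Matrix elements.* For $t\le\tau$, by (3.2) and (3.3), the process $\langle x,G_ty\rangle$ has drift $O(K\eta_t^{-2}\sqrt{J_xJ_y})$ and quadratic variation rate $O(\eta_t^{-2}J_xJ_y)$. Take $y=x$ and apply Itô's formula to $J_x^q$. Gronwall's lemma and (3.1) give
$$\|J_x(t\wedge\tau)\|_{L^q}\lesssim J_x(0)\lesssim(K/\sigma)\|Rx\|^2.$$
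The Burkholder–Davis–Gundy and Minkowski inequalities then give
$$\|\langle x,(G_\tau-M)y\rangle\|_{L^q}\lesssim(K/\sigma)\|Rx\|\|Ry\|.$$
The same bound holds for $M-R=-R\,\omega(1+\omega R)^{-1}R$. Replace $x,y$ by $R^{-1}x,R^{-1}y$ to finish. ∎

## 4. Comparison

**Proposition 5.** Fix a smooth real function $f$ with compactly supported derivative, and a smooth $\varphi:\mathbb R^m\to\mathbb R$ that is bounded together with all its derivatives. Let $V_1,\dots,V_m$ be deterministic and self-adjoint, with $\|V_j\|\lesssim\sigma$. Put $O_j=\operatorname{Tr}f((H+V_j)/\sigma)$. If $\sigma\to0$, the values of $\mathbb E\varphi(O_1,\dots,O_m)$ for admissible and for Gaussian entries differ by $o(1)$.

### 4.1 Interpolation

A word $\alpha$ of length $k$ specifies $k$ choices between the matrix units $e_ie_j^*$ and $e_je_i^*$. Let $\partial_{ij}^\alpha$ be the corresponding derivative of a function of a Hermitian matrix, extended complex-linearly in the directions.

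We use the cumulant expansion [KKP, HK]. For a centred real or complex variable $\zeta$, it writes $\mathbb E\,\zeta g(\zeta)$ as a linear combination of the cumulants of order $k=2,\dots,q-1$ times the expected derivatives of $g$ of order $k-1$. The coefficients are universal, and the error is $O(\mathbb E|\zeta|^q\sup|g^{(q-1)}|)$.

Apply this to $\sqrt t\,X+\sqrt{1-t}\,X^{\rm G}$, where $X^{\rm G}$ is an independent Gaussian version of $X$. For $F$ with bounded derivatives we get
$$\frac d{dt}\mathbb EF=\sum_{2\le|\alpha|<q}t^{|\alpha|/2-1}\,\mathbb E\sum_{i\le j}c^\alpha_{ij}\,\partial^\alpha_{ij}F+O\Big(\sum_{|\alpha|=q}\sum_{i\le j}\sup_H|\partial^\alpha_{ij}F|\Big). \tag{4.1}$$
The $c^\alpha_{ij}$ are bounded, deterministic and independent of $t$. Because the off-diagonal second moments match, $c^\alpha_{ij}=0$ when $|\alpha|=2$ and $i\ne j$. Set $c^\alpha_{ij}=0$ for $i>j$.

### 4.2 A norm for resolvents

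For $|\alpha|=3$ let $A^\alpha=(c^\alpha_{ij}R_{ii}R_{jj})_{i,j}$. Then $\|A^\alpha\|_{\rm HS}\lesssim\sum R_{ii}^2\lesssim1$. Let $\mathcal B$ consist of the standard basis and orthonormal bases of left and right singular vectors of each $A^\alpha$ and its transpose. It contains boundedly many bases.

For a unit vector $e$ put $\rho_e=\|Re\|$, $\hat e=Re/\rho_e$ and $\tilde\rho_e=\rho_e^{1-2/q}$. Write $\rho_i=\rho_{e_i}$. In any orthonormal basis, Jensen's and Hölder's inequalities give
$$\sum_e\rho_e^2\le2,\qquad\sum_e\rho_e^3\le\sigma^3,\qquad\Big(\sum_e\tilde\rho_e^3\Big)^{1/3}\lesssim\sigma^{1-6/q}. \tag{4.2}$$
Define a measure of bounded mass on unit vectors by
$$\pi=\sum_{\mathfrak b\in\mathcal B}\sum_{e\in\mathfrak b}\rho_e^2\,\delta_{\hat e}.$$
For any matrix $G$ and any vector $u$ put
$$\|G\|_*=1+\Big(\iint|\langle x,T(G)y\rangle|^q\,\pi(dx)\pi(dy)\Big)^{1/q},$$
$$[u]=\|u\|+\sigma^{-1}\max_{\mathfrak b\in\mathcal B}\Big(\sum_{e\in\mathfrak b}|\langle e,u\rangle|^3\Big)^{1/3}.$$
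Note that $\|G^*\|_*=\|G\|_*$. Finally let $\vartheta=\sigma^{-12/q}$ and
$$u^y(G)=\sigma GR^{-1}y=\sigma y+R\,T(G)y.$$

**Lemma 6.** For every matrix $G$, with $L^q$ norms taken in $\pi(dy)$,
$$\big\|\,\|u^y\|\,\big\|_{L^q}\lesssim\|G\|_*,\qquad\big\|[u^y]\big\|_{L^q}\lesssim\vartheta\|G\|_*, \tag{4.3}$$
$$|G_{ij}-R_{ij}|\le\|G\|_*\frac{\tilde\rho_i\tilde\rho_j}\sigma,\qquad|G_{ij}|\lesssim\vartheta\|G\|_*\sqrt{\rho_i\rho_j},\qquad\|Ge_i\|\lesssim\|G\|_*\frac{\tilde\rho_i}\sigma, \tag{4.4}$$
$$\|u^y_i\|_{L^q}\lesssim\vartheta\|G\|_*\,\sigma\rho_i^{2/q},\qquad|G_{ij}|\lesssim\vartheta\|G\|_*\,\sigma(\rho_i\rho_j)^{2/q}. \tag{4.5}$$

**Proof.** Write $T=T(G)$ and $\tau_y=1+(\int|\langle x,Ty\rangle|^q\pi(dx))^{1/q}$, so that $\|\tau\|_{L^q}\lesssim\|G\|_*$. For $e$ in one of our bases,
$$\langle e,u^y\rangle=\sigma\langle e,y\rangle+\rho_e\langle\hat e,Ty\rangle.$$
Summing squares gives $\|u^y\|\lesssim\tau_y$. Since $\pi$ has an atom of mass at least $\rho_e^2$ at $\hat e$, the last term is at most $\tilde\rho_e\tau_y$. Together with (4.2), this proves (4.3).

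The same atoms give $|\langle\hat e_i,T\hat e_j\rangle|\le\|G\|_*(\rho_i\rho_j)^{-2/q}$ and $\tau_{\hat e_i}\lesssim\|G\|_*\rho_i^{-2/q}$. The identities
$$G_{ij}-R_{ij}=\sigma^{-1}\rho_i\rho_j\langle\hat e_i,T\hat e_j\rangle,\qquad Ge_i=\sigma^{-1}\rho_iu^{\hat e_i}$$
then prove the first and third bounds of (4.4). Since $|R_{ij}|\le\min(\rho_i,\rho_j)$ and $\rho_i\le\sigma$, we get $|G_{ij}|\lesssim\sigma^{-4/q}\|G\|_*\sqrt{\rho_i\rho_j}$. This implies both stated bounds on $|G_{ij}|$.

Finally, $\int|y_i|^q\pi(dy)\le\int|y_i|^2\pi(dy)\lesssim\rho_i^2$. Hence $\|u^y_i\|_{L^q}\lesssim\sigma\rho_i^{2/q}+\tilde\rho_i\|G\|_*$, which gives the first bound of (4.5). ∎

### 4.3 Sums over matrix entries

A *chain of order $r$* is a function of $(i,j)$ of the form
$$\sigma^{-1}\langle u,U_1G_1U_2\cdots G_{r-1}U_r\,u'\rangle,\qquad U_s\in\{e_ie_j^*,\,e_je_i^*\}.$$
The vectors $u,u'$, the matrices $G_s$ and the pattern of choices of $U_s$ do not depend on $(i,j)$. A *term of order $k$* is a product of chains whose orders sum to $k$. Its *size* is the product of $[u]$ over its vectors and of $\vartheta\|G_s\|_*$ over its matrices.

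**Lemma 7.** A term $\mathcal T$ of order $k\le q$ and size $L$ satisfies
$$\sum_i|\mathcal T_{ii}|\lesssim L\sigma^k\quad(k\ge2),\qquad\sum_{i,j}|\mathcal T_{ij}|\lesssim L\sigma^{k-2}\quad(k\ge4),$$
$$\Big|\sum_{i,j}c^\alpha_{ij}\mathcal T_{ij}\Big|\lesssim L\sigma\quad(k=|\alpha|=3).$$

**Proof.** Normalize all vectors so that $[u]=1$. We omit the factors $\vartheta\|G_s\|_*$, each of which is used once. Put $\gamma_i=\rho_i+\sum_u|u_i|$, summing over the vectors in the term. Then
$$\|\gamma\|_2\lesssim1,\qquad\|\gamma\|_\infty\le\|\gamma\|_3\lesssim\sigma.$$
Each of the indices $i,j$ occurs $r$ times in a chain of order $r$. By (4.4), the chain is therefore
$$\lesssim\sigma^{-1}(\gamma_i+\gamma_j)(\gamma_i\gamma_j)^{r/2}. \tag{4.6}$$
For $i=j$, a term with $l$ chains is $\lesssim\sigma^{-l}\gamma_i^{k+l}$. Since $k+l\ge3$, this gives the first claim. For $k\ge4$, (4.6) gives $|\mathcal T_{ij}|\lesssim\sigma^{k-5}\gamma_i^2\gamma_j^2(\gamma_i+\gamma_j)$, and the second claim follows.

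For $k=3$ there are three cases.

*More than one chain.* One chain has order one and is at most $\gamma_i\gamma_j/\sigma$. By (4.6) the term is $\lesssim\sigma^{-2}\gamma_i^2\gamma_j^2(\gamma_i+\gamma_j)$. Its sum is $O(\sigma)$.

*One chain, containing an entry $G_{ij}$ or $G_{ji}$.* The term is $\lesssim\sigma^{-1}\gamma_i\gamma_j(\gamma_i+\gamma_j)(|G_{ij}|+|G_{ji}|)$. By Cauchy–Schwarz, (4.4) and (4.2), its sum is
$$\lesssim\sigma^{-1}\sum_i\gamma_i^2\big(\|Ge_i\|+\|G^*e_i\|\big)\lesssim\sigma.$$

*One chain, with only diagonal entries.* Up to exchanging $i$ and $j$, the term is $\sigma^{-1}\bar u_i(G_1)_{jj}(G_2)_{ii}u'_j$. By (4.4) and (4.2),
$$\sum_i\gamma_i|(G_s)_{ii}-R_{ii}|\lesssim\sigma^2,\qquad\sum_j\gamma_j\big(|(G_s)_{jj}|+R_{jj}\big)\lesssim1.$$
So replacing both $G_s$ by $R$ costs $O(\sigma)$. What remains is $\sigma^{-1}\langle u,Au'\rangle$, where $A$ is $A^\alpha$ or its transpose. Expand it in the singular bases of $A$, which belong to $\mathcal B$. The coordinates of $u$ and $u'$ have $\ell^3$ norm at most $\sigma$, and the singular values have $\ell^3$ norm at most $\|A\|_{\rm HS}\lesssim1$. Hölder's inequality gives $O(\sigma)$. ∎

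### 4.4 Proof of Proposition 5

Let $G=(\Xi-H)^{-1}$, with $\Xi$ from Proposition 4. Let $\chi$ be smooth with $\mathbf 1_{(-\infty,1]}\le\chi\le\mathbf 1_{(-\infty,2]}$. Put
$$\Psi=K^{-2q}\iint|\langle x,T(G)y\rangle|^q\,\pi(dx)\pi(dy),\qquad F=\varphi(O_1,\dots,O_m)\,\chi(\Psi).$$
We bound the derivatives of $F$ deterministically. They vanish unless $\Psi\le2$, so we may assume $\|G\|_*\lesssim K^2$.

*Derivatives of $\Psi$.* The derivative of $G$ in a direction $U$ is $GUG$. So a derivative of order $r$ of $\langle x,T(G)y\rangle$ is a sum of chains of order $r$, with vectors $u^x(G^*)$ and $u^y(G)$. The conjugate $\langle y,T(G^*)x\rangle$ is treated in the same way, with $G$ and $G^*$ exchanged.

Since $q$ is even, a derivative of $\Psi$ of order $k\le q$ is a finite sum of integrals over $(x,y)$. Each integrand is a product of $l\le k$ chains, times a coefficient of modulus $\lesssim K^{-2q}|\langle x,T(G)y\rangle|^{q-l}$. Each chain has one vector depending on $x$ and one depending on $y$. Apply Hölder's inequality on $\pi\otimes\pi$ with exponents $q/(q-l),q,\dots,q$, and then (4.3). The integrated size, including the coefficient, is $\lesssim(\vartheta K^2)^{2k}$.

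*Derivatives of $O_j$.* For bounded non-real $\zeta$ let $G_\zeta=(\sigma\zeta-H-V_j)^{-1}$ and $B=\sigma\zeta-V_j-\Xi$. The resolvent identity gives
$$G_\zeta=G+GQG,\qquad Q=-B+BG_\zeta B,\qquad\|Q\|\lesssim K^4\sigma/|\operatorname{Im}\zeta|.$$
Hence $\langle x,(T(G_\zeta)-T(G))y\rangle=\sigma^{-1}\langle u^x(G^*),Qu^y(G)\rangle$. By (4.3),
$$\|G_\zeta\|_*\lesssim K^8/|\operatorname{Im}\zeta|. \tag{4.7}$$

Apply the Helffer–Sjöstrand formula to $(\mathrm i-x)f'(x)$. It gives a fixed, compactly supported complex measure $\mathfrak m$, which integrates every negative power of $|\operatorname{Im}\zeta|$, such that
$$f'(x)=\int(\zeta-x)^{-1}(\mathrm i-x)^{-1}\,\mathfrak m(d\zeta).$$
Using $e_a=\rho_aR^{-1}\hat e_a$, the derivative of $O_j$ in a direction $U$ is
$$\sigma\int\operatorname{Tr}(G_{\mathrm i}UG_\zeta)\,\mathfrak m(d\zeta)=\int\sum_a\rho_a^2\,\sigma^{-1}\big\langle u^{\hat e_a}(G_{\mathrm i}^*),\,U\,u^{\hat e_a}(G_\zeta)\big\rangle\,\mathfrak m(d\zeta).$$
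Further derivatives produce chains of higher order. By (4.3), (4.7) and Cauchy–Schwarz, a derivative of order $k$ is an integral of chains with integrated size $\lesssim(\vartheta K^8)^{2k}$.

*Conclusion.* Put $L_0=(\vartheta K^8)^2=K^{16}\sigma^{-0.24}$. By the chain rule, a derivative of $F$ of order $k\le q$ is an integral of terms of order $k$, against a measure that does not depend on $(i,j)$. The integrated size is $\lesssim L_0^k$. By Lemma 7, the main sum in (4.1) is
$$\lesssim L_0^2\sigma^2+\sum_{k=3}^{q-1}L_0^k\sigma^{k-2}\lesssim K^{48}\sigma^{0.28}.$$

For the remainder in (4.1), repeat the same Hölder estimates with (4.5) in place of (4.3). A term of order $q$ with $l$ chains has prefactor $\sigma^{-l}$ and $q+l$ vector or matrix entries. Each of $i,j$ occurs $q$ times. Hence
$$\sup_H|\partial^\alpha_{ij}F|\lesssim(L_0\sigma)^q\rho_i^2\rho_j^2\qquad(|\alpha|=q).$$
The sum over $i,j$ is $O((L_0\sigma)^q)=o(1)$. Thus $\mathbb EF$ changes by $o(1)$ along the interpolation.

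For Gaussian entries, Proposition 4 gives $\mathbb E\mathbf 1_\Omega\Psi\lesssim K^{-q}$, so $\mathbb E\chi(\Psi)\to1$. The comparison just proved, with $\varphi=1$, shows that $\mathbb E\chi(\Psi)\to1$ for admissible entries too. We may therefore remove the cutoff at both ends. ∎

## 5. Proofs of the remaining statements

**Theorem 1(b).** Let $n_+$ count positive eigenvalues. Put $\Pi=I$ in the Wigner model and $\Pi=\Pi_2$ in the covariance model. Then
$$\mathcal N(a):=\#\{i:x_i>a\}=n_+(H-a\sigma\Pi).$$
In the covariance model this follows by taking the Schur complement of the block $-\Lambda$.

Fix $\varepsilon\in(0,1)$ and real $a_1,\dots,a_m$. Choose smooth functions with $\mathbf 1_{[0,\infty)}\le f\le\mathbf 1_{(-\varepsilon,\infty)}$ and $\mathbf 1_{[j,\infty)}\le\varphi_j\le\mathbf 1_{(j-1,\infty)}$. Apply Proposition 5 with $\varphi=\prod\varphi_j$ and $V_j=-a_j\sigma\Pi$. Since $x_j>a_j$ means $\mathcal N(a_j)\ge j$, we get
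$$\mathbb P(x_j>a_j\ \forall j)\le\mathbb P_{\rm Gauss}\big(n_+(H-a_j\sigma\Pi+\varepsilon\sigma)\ge j\ \forall j\big)+o(1).$$
Using $f(\cdot-\varepsilon)$ gives the matching lower bound, with $-\varepsilon\sigma$.

In the Wigner model the extra $\pm\varepsilon\sigma$ just shifts $a_j$ by $\varepsilon$. In the covariance model it also replaces $\Lambda$ by $\Lambda\mp\varepsilon\sigma$. This moves the eigenvalues of $Y^*\Lambda^{-1}Y$ by at most $2\varepsilon\sigma\|\Lambda^{-1}Y\|^2$. Since $\Lambda^{-1}\le n^{-1/2}$ and $\Lambda^{-1}\le R_1$, Chevet's inequality for Gaussian $Y$ gives
$$\mathbb E\|\Lambda^{-1}Y\|\lesssim\sqrt n\,\|\Lambda^{-1}\|+\|\Lambda^{-1}\|_{\rm HS}\le2.$$
Now use part (a) and let $\varepsilon\to0$. Every limit point of $\mathbb P(x_j>a_j\ \forall j)$ lies between $Q_b(x_j>a_j\ \forall j)$ and $Q_b(x_j\ge a_j\ \forall j)$. This proves weak convergence. ∎

**Theorem 1(d).** Let $\sigma\ge\sigma_0>0$, and assume $D_{11}=\lambda_1(D)$. Note that $\sigma\le1$ and $r_1\ge\sigma^3$. By compactness of $\nabla$, continuity of $Q_b$ and part (c), the Gaussian laws of $x_1$ are tight, uniformly over all deformations. Gaussian concentration then gives $Q_b(x_1\ge t)\le Ce^{-c\sigma_0^2t^2}$ for $t\geq 0$.

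The edge $E(D)=\min_{\xi>\lambda_1(D)}\big(\xi+\operatorname{Tr}(\xi-D)^{-1}\big)$ is convex in $D$, with gradient $R_1^2$. So $E(D+Ae_1e_1^*)\ge E(D)+\sigma_0^6A$ for $A>0$.

Change only the Gaussian entry $X_{11}=g$. Replace it by $g+A$ or $g-A$, each with probability $1/(4A^2)$. Otherwise replace it by $c_Ag$, with $c_A$ chosen to preserve the variance. For large fixed $A$ these entries are admissible, and uniform tightness gives
$$\mathbb P(x_1\ge\sigma_0^6A/2)\ge1/(8A^2).$$
For large $A$ this exceeds the Gaussian tail bound. ∎

**Theorem 2.** We have $\sigma^3\le r_1+n^{-1/2}\le2$, without the term $n^{-1/2}$ in the Wigner model. So $r_1/\sigma\to0$ forces $\sigma\to0$, and Theorem 1(b), (c) apply with $b=0$. For the converse, pass to a subsequence along which $(r_i/\sigma)\to b$. Then $Q_b=Q_0$, so $b=0$. ∎

**Corollary 3.** (a) If the multiplicity is $k$, then $r_1/\sigma\le k^{-1/3}$.

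(b) Put $\delta=a\sqrt N/M$ and $d=1/r_1$, so that $r_i=(d+(i-1)\delta)^{-1}$ for $i\le M$. The zero eigenvalues of $P_N$ contribute at most $\theta^{-2}$ to $\operatorname{Tr}R_1^2$ and at most $N^{-1/2}$ to $\operatorname{Tr}R_1^3$. Hence $\sum_{i\le M}r_i^2\asymp1$, which gives $d\lesssim\sqrt M=o(M\delta)$. Therefore
$$\sum_{i\le M}r_i^k\asymp d^{-k}(1+d/\delta)\qquad(k=2,3).$$
It follows that $d\asymp1+M/\sqrt N$, $\sigma^3\asymp1/d$ and $r_1/\sigma\asymp d^{-2/3}$. If $M\gg\sqrt N$, Theorem 2 applies, and $\sigma/\sqrt N\asymp(MN)^{-1/3}$.

(c) For Gaussian entries and a fixed number of critical spikes, [BV] proves joint convergence to a non-degenerate limit. The scale is $N^{-1/6}$ for $X+D$. For $Y^*\Sigma Y$ it is $(\sqrt n+\sqrt p)(n^{-1/2}+p^{-1/2})^{1/3}$, with $n,p\to\infty$.

Pass to a subsequence as in Theorem 1. By parts (a), (c) and the convergence of types theorem, their normalization and ours differ by affine maps that converge to an invertible one. In the covariance model with $k$ spikes, $\operatorname{Tr}R_1^2=1$ gives $\xi\sqrt n\ge\sqrt n+\sqrt{p-k}$. Hence $\sigma\to0$ in both models, and Theorem 1(b) transfers the limit. ∎
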